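# Sharp conditions for Sobolev regularity and boundary attainment in convex problems with linear growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study convex integrals of linear growth that depend on the gradient or the symmetric gradient of a vector-valued map. We show that relaxed minimizers have no singular part in the whole ellipticity range $\mu\le3$, without any boundedness or structure assumption. The previous unconditional range was $\mu<1+2/n$ (and $\mu\le2$ for gradients in the plane). If $\lambda(t)$ is the least eigenvalue of $D^2F$ at distance about $t$ from the origin, the sharp condition is $\int^\infty\sqrt{t\lambda(t)}\,dt=\infty$. Under the stronger condition $\int^\infty t\lambda(t)\,dt=\infty$, the unrelaxed Dirichlet problem is solvable on every Lipschitz domain. Both conditions are necessary for radial integrands with doubling second derivative. When the first fails, minimizers can have both jump and Cantor parts.

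## 1. Introduction

### Setting

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain with outer normal $\nu$. We treat two operators at once:

- $\mathbb A=D$, acting on maps into $\mathbb R^N$, with $V=\mathbb R^{N\times n}$ and $b\otimes_{\mathbb A}\nu=b\otimes\nu$;
- $\mathbb A=E=\frac12(D+D^T)$, acting on maps into $\mathbb R^n$, with $V=\mathbb R^{n\times n}_{\rm sym}$ and $b\otimes_{\mathbb A}\nu=\frac12(b\otimes\nu+\nu\otimes b)$.

Write $W^{\mathbb A}$ for the space of $u\in L^1$ with $\mathbb Au\in L^1$, that is, $W^{1,1}$ or $LD$. Let $W_0^{\mathbb A}$ be the closure of $C_c^\infty$ in it. Write $BV^{\mathbb A}$ for $BV$ or $BD$, respectively.

Throughout, $F:V\to\mathbb R$ is convex and satisfies $|z|/L-L\le F(z)\le L(1+|z|)$. In particular $F$ is Lipschitz. Its recession function is $F^\infty(z)=\lim_{s\to\infty}F(sz)/s$. Given $u_0\in W^{\mathbb A}(\Omega)$, the Dirichlet problem is

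$$\text{minimize}\quad \mathcal F(v)=\int_\Omega F(\mathbb Av)\,dx\quad\text{over }u_0+W^{\mathbb A}_0(\Omega).\tag{P}$$

Let $m$ be the infimum. A *generalized minimizer* is an $L^1$-limit of a minimizing sequence. Generalized minimizers exist and lie in $BV^{\mathbb A}(\Omega)$. They can fail to solve (P) in two ways: $\mathbb Au$ may have a singular part, and $u$ may miss the boundary data.

### Known results

An integrand $F\in C^2(V)$ is *$\mu$-elliptic*, where $\mu>1$, if

$$L^{-1}(1+|z|)^{-\mu}|\xi|^2\le D^2F(z)[\xi,\xi]\le L(1+|z|)^{-1}|\xi|^2 .$$

The area integrand has $\mu=3$.

*The singular part.* It is known to vanish in the following cases.

- If $\mu<1+2/n$. This goes back to Bildhauer and Fuchs, see [Bi], and is due to Gmeineder [G1] in $BD$. Beck, Gmeineder and Schäffner [BGS] added the case $n=\mu=2$ in $BV$.
- If $\mu\le3$ and the minimizer is locally bounded. This is due to Bildhauer [Bi] and Beck and Schmidt [BS], and to Beck, Eitler and Gmeineder [BEG] in $BD$. For systems, local boundedness is available under additional structure conditions on $F$.

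Without boundedness, even the range $\mu<1+2/(n-1)$ is recorded as open in [BGS] and [G2].

For each $\mu>3$, Gmeineder [G2] constructed a non-radial integrand with a minimizer that jumps. He left open whether radial symmetry restores $W^{1,1}$-regularity, and whether Cantor parts can occur. For radial integrands, De Filippis [DF] constructed minimizers that are not locally Lipschitz but still lie in $W^{1,1}$.

*The boundary data.* Beck, Bulíček and Maringová [BBM] treated $N=1$ and $F(z)=f(|z|)$ with $f''$ doubling. They proved that (P) has a Lipschitz solution for all $C^1$ domains with an exterior ball condition and all $C^{1,1}$ data if and only if $\int_1^\infty tf''(t)\,dt=\infty$. Their proof uses scalar barriers. For systems, Meyer [Me] proved attainment of rough data on uniformly convex parts of the boundary, under a quasi-isotropy condition on $F^\infty$.

### New results

For the interior theorem we assume

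$$F\in C^2(V\setminus\{0\}),\qquad |z|^2|D^2F(z)|\le L(1+|z|),\tag{H}$$

and we set

$$\lambda(t)=\min\{D^2F(z)[\xi,\xi]:\ t\le|z|\le2t,\ |\xi|=1\}.$$

**Theorem A (no singular part).** *Assume* (H) *and*

$$\int_1^\infty\sqrt{t\lambda(t)}\,dt=\infty.\tag{I}$$

*Then every generalized minimizer belongs to $W^{\mathbb A}(\Omega)$. If $F$ is strictly convex, any two generalized minimizers differ by a constant ($\mathbb A=D$) or by an infinitesimal rigid motion ($\mathbb A=E$).*

This covers every $\mu$-elliptic integrand with $\mu\le3$, in all dimensions. It also covers $\lambda(t)\sim t^{-3}(\log t)^{-2}$.

**Theorem B (boundary attainment).** *Let $F$ be convex with linear growth, not necessarily differentiable. Assume*

$$\sup_{s>0}\,\big[F^\infty(s\xi)-F(s\xi)\big]=\infty\quad\text{for all }\xi=b\otimes_{\mathbb A}e\text{ with }b\ne0,\ |e|=1.\tag{B}$$

*If $u_0\in W^{2,1}(\Omega)$, then every generalized minimizer has the same trace as $u_0$.*

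**Corollary C (solvability).** *Assume* (H) *and $\int_1^\infty t\lambda(t)\,dt=\infty$. Then* (P) *has a solution for every bounded Lipschitz domain and every $u_0\in W^{2,1}(\Omega)$. It is unique if $F$ is strictly convex.*

Neither integral condition can be weakened.

**Theorem D (sharpness).** *Let $\mathbb A=D$ and $F(z)=f(|z|)$, where $f\in C^2([0,\infty))$, $f'(0)=0$, $f'(\infty)=1$, $f''>0$ on $(0,\infty)$, and*

$$f''(s)\le c_f\,f''(t)\qquad\text{for }s\ge1,\ t\in[s/2,2s].\tag{1.1}$$

1. *For each $N\ge1$, problem* (P) *is solvable for all bounded Lipschitz $\Omega$ and all $u_0\in W^{2,1}(\Omega)$ if and only if $\int_1^\infty tf''(t)\,dt=\infty$.*
2. *If $\int_1^\infty\sqrt{tf''(t)}\,dt=\infty$, then all generalized minimizers lie in $W^{1,1}$. If this integral is finite and $N=1$, then there are a convex domain $\Omega$ and $u_0\in W^{1,1}(\Omega)$ such that every generalized minimizer has a nonzero jump part and a nonzero Cantor part.*

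Part 2 settles both questions from [G2] mentioned above. For the model family $f'(t)=t(1+t^p)^{-1/p}$ of [BBM], there are exactly three regimes:

- for $p\le1$, problem (P) is always solvable for $W^{2,1}$ data;
- for $1<p\le2$, minimizers lie in $W^{1,1}$ but may miss smooth data;
- for $p>2$, they need not even lie in $SBV$.

Finally, let $\Sigma$ be the set of $x\in\Omega$ for which there is no $z\in V$ with $r^{-n}|\mathbb Au-z\mathcal L^n|(B_r(x))\to0$. For $\mu$-elliptic $F$, a generalized minimizer is $C^{1,\alpha}$ near every point outside $\Sigma$ [AG, G1]. Thus $\Sigma$ is the usual singular set.

**Theorem E (singular set).** *Let $F$ be $\mu$-elliptic for some $\mu>1$. Then every generalized minimizer satisfies*

$$\dim_{\mathcal H}\Sigma\le n-\min\Big\{2,\frac2{\mu-1}\Big\}.$$

*If* (I) *also holds, in particular if $\mu\le3$, then $\mathcal H^{n-1}(\Sigma)=0$.*

Theorem A is qualitative. The earlier results give higher gradient integrability in their ranges, and we do not claim that here. Nor do we claim Lipschitz regularity for systems.

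### Method

We use neither the Euler–Lagrange system nor viscosity approximations. We compare a minimizer with its own mollification at scale $h$. The mollification gains the defect in Jensen's inequality. If it is localized by domain variations, the cost is $O(h^2)$ in the interior and $O(h)$ at the boundary, with constants that involve only $L^1$ norms. All positive results follow from these two bounds.

Mollification and Jensen's inequality were used for partial regularity by Anzellotti and Giaquinta [AG]. Translating across a Lipschitz boundary is in the spirit of Savaré [Sa]. The step leading to (4.1) is a version of the Modica–Mortola trick.

## 2. Preliminaries

We normalize $F(0)=0$. For $u\in BV^{\mathbb A}$ write $\mathbb Au=\mathbb A^au\,\mathcal L^n+\mathbb A^su$, and define the measure

$$F(\mathbb Au)=F(\mathbb A^au)\,\mathcal L^n+F^\infty\Big(\frac{d\mathbb A^su}{d|\mathbb A^su|}\Big)|\mathbb A^su|.$$

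We use the following standard facts.

**(F1)** Generalized minimizers are exactly the minimizers over $BV^{\mathbb A}(\Omega)$ of

$$\overline{\mathcal F}(u)=F(\mathbb Au)(\Omega)+\int_{\partial\Omega}F^\infty\big((u_0-u)\otimes_{\mathbb A}\nu\big)\,d\mathcal H^{n-1},$$

and $\min\overline{\mathcal F}=m$ [Bi, BS, GK].

**(F2)** For $0\le\phi\in C_c$, the integral $\int\phi\,dF(\mathbb Au)$ is lower semicontinuous under weak\* convergence of $\mathbb Au$ [AFP, §2.6].

**(F3)** The measure $|\mathbb Au|$ vanishes on $\mathcal H^{n-1}$-null sets [AFP, ACD].

**(F4)** If $u\in BV^{\mathbb A}(\Omega)$ is extended by $u_0\in W^{1,1}(\mathbb R^n)$, the extension $\bar u$ lies in $BV^{\mathbb A}(\mathbb R^n)$. The restriction of $\mathbb A\bar u$ to $\partial\Omega$ is $(u_0-u)\otimes_{\mathbb A}\nu\,\mathcal H^{n-1}$. Moreover, $W_0^{\mathbb A}$ consists of the maps in $W^{\mathbb A}$ with zero trace [AFP, Ba, Te].

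**(F5)** If $g$ is Lipschitz with compact support and $\tau>0$, then the Hausdorff content satisfies $\mathcal H^{n-1}_\infty(\{g\ge\tau\})\le C\tau^{-1}\int|\nabla g|$. This is Gustin's boxing inequality [Gu] combined with the coarea formula.

### The Jensen gap

Fix a smooth radial mollifier $\rho$ that is positive exactly on the open unit ball, and let $\rho_h=h^{-n}\rho(\cdot/h)$. Like every nonnegative $C_c^2$ function, it satisfies $|\nabla\rho|^2\le C\rho$. Put

$$P_h=\rho_h*\mathbb Au,\qquad G_h=G_h[u]=\rho_h*F(\mathbb Au)-F(P_h).$$

Let $F^*$ be the convex conjugate of $F$. If $F^*(\sigma)<\infty$, then

$$\beta_\sigma=F(\mathbb Au)-\sigma:\mathbb Au+F^*(\sigma)\mathcal L^n$$

is a nonnegative measure, by Fenchel's inequality. The same inequality gives

$$G_h(x)=\min_\sigma\,(\rho_h*\beta_\sigma)(x)\ge0,\tag{2.1}$$

and every $\sigma\in\partial F(P_h(x))$ attains the minimum.

**Lemma 1.** *Fix $x$ and $h$, and write $P=P_h(x)$. Suppose that $t>0$, $\ell\ge0$, and $D^2F\ge\ell\,\mathrm{Id}$ on the ball of radius $t/2$ about $P$. Let*

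$$o=\big(\rho_h*|\mathbb Au-P\mathcal L^n|\big)(x),\qquad M_h(x)=h^{-n}|\mathbb Au|(B_h(x)).$$

*Then*

$$t\ell\,o^2\le4\,G_h(x)\,(t+o),\tag{2.2}$$

$$t\ell\,h^2|\nabla P_h(x)|^2\le C\,G_h(x)\,\big(t+M_h(x)\big).\tag{2.3}$$

*Proof.* Let $B(z)=F(z)-F(P)-DF(P):(z-P)$ and $s=|z-P|$. For $s\le t/2$ we have $B(z)\ge\ell s^2/2$. By convexity, $B(z)\ge t\ell s/4$ for $s\ge t/2$. Hence

$$B(z)\ge\frac{t\ell}4\,\frac{s^2}{t+s},\qquad B^\infty(\xi)\ge\frac{t\ell}4|\xi|.$$

Now put $s=|\mathbb A^au-P|$ and $\omega=\frac{s^2}{t+s}\mathcal L^n+|\mathbb A^su|$. Taking $\sigma=DF(P)$ in (2.1) gives

$$t\ell\,(\rho_h*\omega)(x)\le4G_h(x).$$

By Cauchy–Schwarz, $o^2\le(\rho_h*\omega)(x)\,(t+o)$. This proves (2.2).

Since $\int\nabla\rho=0$ and $|\nabla\rho|\le C\sqrt\rho$,

$$h|\nabla P_h(x)|\le Ch^{-n}\int_{B_h(x)}\rho\Big(\frac{x-y}h\Big)^{1/2}d|\mathbb Au-P\mathcal L^n|(y).$$

By Cauchy–Schwarz and $|P|\le CM_h(x)$, the square of the right side is at most $C(\rho_h*\omega)(x)\,(t+M_h(x))$. This proves (2.3). ∎

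## 3. Two estimates for the gap

Let $u$ be a generalized minimizer. Choose $u_j\in u_0+C_c^\infty(\Omega)$ with $u_j\to u$ in $L^1$ and $\mathcal F(u_j)\to m$. Then $\mathbb Au_j$ is bounded in $L^1$ and converges weakly\* to $\mathbb Au$. By (F2),

$$G_h[u]\le\liminf_{j\to\infty}G_h[u_j]\quad\text{pointwise}.\tag{3.1}$$

For a smooth diffeomorphism $\Phi$, define the pullback $\Phi^*v$ and a linear map $T_\Phi(x):V\to V$ as follows.

- If $\mathbb A=D$, let $\Phi^*v=v\circ\Phi$ and $T_\Phi z=z\,D\Phi$.
- If $\mathbb A=E$, let $\Phi^*v=D\Phi^T(v\circ\Phi)$ and $T_\Phi z=D\Phi^Tz\,D\Phi$.

The chain rule gives

$$\mathbb A(\Phi^*v)=T_\Phi(\mathbb Av\circ\Phi)+R_\Phi v,\tag{3.2}$$

where $R_\Phi v=0$ if $\mathbb A=D$, and $R_\Phi v=\sum_k(v^k\circ\Phi)D^2\Phi^k$ if $\mathbb A=E$.

**Proposition 2.** *Assume* (H)*, and let $U\Subset\Omega$ be open. Then $\int_UG_h[u]\,dx\le Ch^2$ for all small $h$.*

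*Proof.* By (3.1) and Fatou's lemma, it suffices to prove

$$\int_UG_h[v]\,dx\le\mathcal F(v)-m+Ch^2\int_\Omega(1+|\mathbb Av|)\,dx\tag{3.3}$$

for all $v\in u_0+W_0^{\mathbb A}$ and $h<h_0$, with $C$ and $h_0$ independent of $v$.

Fix $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$ and $\zeta=1$ on $U$. Both sides of (3.3) are continuous in $W^{\mathbb A}$. So we may assume that $v$ is smooth near $\operatorname{supp}\zeta$.

For small $a\in\mathbb R^n$, the map $\Phi_a(x)=x+\zeta(x)a$ is a diffeomorphism of $\Omega$. It equals the identity outside $\operatorname{supp}\zeta$. Define

$$\tilde v=\int\rho(y)\,\Phi_{hy}^*v\,dy,\qquad Z_a=T_{\Phi_a}(\mathbb Av\circ\Phi_a).$$

Then $\tilde v-v\in C_c^\infty(\Omega)$. By (3.2),

$$\mathbb A\tilde v=\int\rho(y)Z_{hy}\,dy+R,\qquad R=\int\rho(y)\,R_{\Phi_{hy}}v\,dy.$$

*Step 1: the remainder is of second order.* Only the case $\mathbb A=E$ needs proof. Since $\rho$ is radial, $y\rho(y)=-\nabla\varrho(y)$ for a smooth $\varrho$ supported in $\overline B_1$. Integration by parts in $y$ gives

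$$R(x)=hD^2\zeta(x)\int\rho(y)\,y\cdot v\big(x+h\zeta(x)y\big)\,dy
=h^2\zeta(x)D^2\zeta(x)\int\varrho(y)\,(\operatorname{div}v)\big(\Phi_{hy}(x)\big)\,dy.$$

As $\operatorname{div}v=\operatorname{tr}Ev$, we obtain $\|R\|_1\le Ch^2\|\mathbb Av\|_1$.

*Step 2: the averaged energy changes to second order.* Let $I(a)=\int_\Omega F(Z_a)\,dx$. A change of variables gives

$$I(a)=\int_\Omega F\big(S(a,x)\,\mathbb Av(x)\big)\,J(a,x)\,dx,$$

where $S(a,\cdot)=T_{\Phi_a}\circ\Phi_a^{-1}$ and $J(a,\cdot)=\det D\Phi_a^{-1}$. For small $a$, both $S$ and $J$ are smooth with bounded derivatives, and $\|S-\mathrm{Id}\|\le\frac12$.

By (H) and the Lipschitz bound on $F$, for every $z\in V$ the function $a\mapsto F(S(a,x)z)J(a,x)$ is $C^2$, with second derivatives bounded by $C(1+|z|)$. Therefore

$$I(a)+I(-a)\le2\mathcal F(v)+C|a|^2\int_\Omega(1+|\mathbb Av|)\,dx.$$

Since $\rho$ is even,

$$\int\rho(y)I(hy)\,dy\le\mathcal F(v)+Ch^2\int_\Omega(1+|\mathbb Av|)\,dx.$$

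*Step 3: comparison.* The function

$$\int\rho(y)F(Z_{hy})\,dy-F\Big(\int\rho(y)Z_{hy}\,dy\Big)$$

is nonnegative on $\Omega$ by Jensen's inequality. On $U$ each $\Phi_a$ is a translation, so there this function equals $G_h[v]$. Hence

$$m\le\mathcal F(\tilde v)\le\int\rho(y)I(hy)\,dy-\int_UG_h[v]\,dx+C\|R\|_1 .$$

Steps 1 and 2 now give (3.3). ∎

The next estimate does not use (H). Suppose $u_0\in W^{2,1}(\Omega)$, and extend it to a compactly supported map in $W^{2,1}(\mathbb R^n)$. Extend $u$ and $u_j$ by $u_0$ outside $\Omega$, and call the extensions $\bar u$ and $\bar u_j$.

**Proposition 3.** *For all small $h$, $\int_{\mathbb R^n}G_h[\bar u]\,dx\le Ch$.*

*Proof.* Since $\Omega$ is Lipschitz, there is $X\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ with $X\cdot\nu\ge3$ a.e. on $\partial\Omega$ [Gr, Lemma 1.5.1.9]. Let $\Phi=\mathrm{id}+hX$. We claim that, for small $h$,

$$B_h(\Phi(x))\cap\Omega=\emptyset\qquad\text{for all }x\notin\Omega.\tag{3.4}$$

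Choose $r>0$ such that $|X(x)-X(x')|\le1$ whenever $|x-x'|\le r$. If $e\in B_1(X(x))$, then $e\cdot\nu>0$ a.e. on $\partial\Omega\cap B_r(x)$. Thus $\partial_e\mathbf 1_\Omega\le0$ in $B_r(x)$. If $h|e|<r/2$ and $x+he\in\Omega$, it follows that almost every point near $x$ lies in $\Omega$. For a Lipschitz domain this forces $x\in\Omega$, which proves (3.4).

Let $w=\bar u_j-u_0\in C_c^\infty(\Omega)$ and $\tilde w=\Phi^*(\rho_h*w)$. By (3.4), $\tilde w\in C_c^\infty(\Omega)$. By (3.2),

$$\|\mathbb A\tilde w-(\rho_h*\mathbb Aw)\circ\Phi\|_1\le Ch\big(\|w\|_1+\|\mathbb Aw\|_1\big)\le Ch,$$

uniformly in $j$. Since $\mathbb Au_0\in W^{1,1}(\mathbb R^n)$, we also have $\|\mathbb Au_0-(\rho_h*\mathbb Au_0)\circ\Phi\|_1\le Ch$.

Now $F$ is Lipschitz, $F(0)=0$, and $\det D\Phi=1+O(h)$. Therefore

$$m+\int_{\mathbb R^n\setminus\Omega}F(\mathbb Au_0)\le\int_{\mathbb R^n}F(\mathbb Au_0+\mathbb A\tilde w)\le\int_{\mathbb R^n}F(\rho_h*\mathbb A\bar u_j)+Ch.$$

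On the other hand,

$$\int_{\mathbb R^n}\rho_h*F(\mathbb A\bar u_j)=\mathcal F(u_j)+\int_{\mathbb R^n\setminus\Omega}F(\mathbb Au_0).$$

Subtracting gives $\int G_h[\bar u_j]\le\mathcal F(u_j)-m+Ch$. Inequality (3.1) holds equally for the extensions, so Fatou's lemma finishes the proof. ∎

## 4. Proof of Theorem A

Fix a compact set $K$ and an open set $U$ with $K\subset U\Subset\Omega$. Define

$$\Psi(s)=\int_1^{\max\{1,\,2s/3\}}\sqrt{t\lambda(t)}\,dt.$$

By (H), $t\lambda(t)\le2L$ for $t\ge1$. So $\Psi$ is Lipschitz and $\Psi(s)\le Cs$. By (I), $\Psi(s)\to\infty$ as $s\to\infty$.

*Step 1: a uniform $W^{1,1}$ bound.* Suppose $|P_h(x)|>3/2$, and put $t=\frac23|P_h(x)|$. The ball of radius $t/2$ about $P_h(x)$ lies in $\{t\le|z|\le2t\}$. So (2.3) applies with $\ell=\lambda(t)$. Since $t\le CM_h(x)$, we get

$$|\nabla\Psi(|P_h|)|\le Ch^{-1}\sqrt{G_hM_h}\le C\big(h^{-2}G_h+M_h\big)\quad\text{a.e. in }U.$$

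By Fubini, $\int_UM_h\le C|\mathbb Au|(\Omega)$. Proposition 2 therefore gives, for all small $h$,

$$\|\Psi(|P_h|)\|_{W^{1,1}(U)}\le C.\tag{4.1}$$

Multiply $\Psi(|P_h|)$ by a cutoff that equals $1$ on $K$, and apply (F5). For the sets $S_{h,s}=K\cap\{|P_h|\ge s\}$ and large $s$, this yields

$$\mathcal H^{n-1}_\infty(S_{h,s})\le C/\Psi(s),\tag{4.2}$$

with $C$ independent of $h$ and $s$.

*Step 2: sets of small content carry little mass.* For every $\varepsilon>0$ there is $\delta>0$ such that every Borel set $S\subset\Omega$ with $\mathcal H^{n-1}_\infty(S)<\delta$ satisfies $|\mathbb Au|(S)<\varepsilon$.

Otherwise there are sets $S_k$ with content less than $2^{-k}$ and $|\mathbb Au|(S_k)\ge\varepsilon$. The set $\limsup_kS_k$ has zero content, so it is $\mathcal H^{n-1}$-null. Its $|\mathbb Au|$-measure is at least $\varepsilon$, because $|\mathbb Au|$ is finite. This contradicts (F3).

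*Step 3: equi-integrability.* Choose $s$ so large that the right side of (4.2) is less than $\delta$. Hausdorff content is translation invariant. So, for all small $h$,

$$\int_{S_{h,s}}|P_h|\,dx\le\int\rho_h(y)\,|\mathbb Au|(S_{h,s}-y)\,dy\le\varepsilon.$$

Thus $(P_h)$ is equi-integrable on $K$. Since $P_h\to\mathbb Au$ in distributions, the Dunford–Pettis theorem shows that $\mathbb Au$ is absolutely continuous in the interior of $K$. As $K$ is arbitrary and $\mathbb Au$ is a finite measure, $\mathbb Au\in L^1(\Omega)$.

Finally, let $F$ be strictly convex, and let $u,v$ be generalized minimizers. Both lie in $W^{\mathbb A}$. If $\mathbb Au\ne\mathbb Av$, then $\overline{\mathcal F}(\frac{u+v}2)<m$, contradicting (F1). Hence $\mathbb A(u-v)=0$. ∎

## 5. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Here $P_h$ and $G_h$ refer to $\bar u$. Let $b=u_0-u$ on $\partial\Omega$, in the sense of traces.

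We have $\mathcal H^{n-1}(\partial\Omega\cap B_h(x))\le Ch^{n-1}$ for all $x$. By Fubini and Proposition 3,

$$\int_{\partial\Omega}\int_{B_1}G_h(x_0+hy)\,dy\,d\mathcal H^{n-1}(x_0)\le\frac Ch\int_{\mathbb R^n}G_h\,dx\le C.$$

By Fatou's lemma, it suffices to prove the following claim.

**Claim.** *For $\mathcal H^{n-1}$-a.e. $x_0\in\partial\Omega$ with $b(x_0)\neq0$, and every $y\in B_1$, we have $G_h(x_0+hy)\to\infty$ as $h\to0$.*

Write $\nu=\nu(x_0)$ and $\xi=b(x_0)\otimes_{\mathbb A}\nu$. At $\mathcal H^{n-1}$-a.e. $x_0\in\partial\Omega$ the following hold.

- (a) The sets $(\Omega-x_0)/h$ converge in $L^1_{\rm loc}$ to $\{z\cdot\nu<0\}$.
- (b) The measures $h^{1-n}\mathbb A\bar u(x_0+h\,\cdot)$ converge locally weakly\* to $\xi\,\mathcal H^{n-1}$ restricted to $\nu^\perp$.
- (c) The averages of $|\mathbb Au_0|$ over $B_{2h}(x_0)$ stay bounded.

Property (b) follows from (F4), the rectifiability of $\partial\Omega$, and the fact that a finite measure giving no mass to $\partial\Omega$ has zero $(n-1)$-density at $\mathcal H^{n-1}$-a.e. point of $\partial\Omega$. Property (c) holds because $\mathcal H^{n-1}$-a.e. point is a Lebesgue point of a $W^{1,1}$ function. See [AFP] for these facts.

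Fix $y\in B_1$ and put $x_h=x_0+hy$. By (b),

$$hP_h(x_h)\to\theta\xi,\qquad\theta=\int_{\nu^\perp}\rho(y-z)\,d\mathcal H^{n-1}(z)>0.$$

Choose $\sigma_h\in\partial F(P_h(x_h))$. These subgradients are bounded, and $\sigma_h:P_h(x_h)\ge F(P_h(x_h))$ because $F(0)=0$. Multiplying by $h$ and passing to the limit gives $\liminf\sigma_h:\xi\ge F^\infty(\xi)$. Hence, for each $s>0$,

$$\liminf_{h\to0}F^*(\sigma_h)\ge\liminf_{h\to0}\big(s\,\sigma_h:\xi-F(s\xi)\big)\ge F^\infty(s\xi)-F(s\xi).$$

By (B), $F^*(\sigma_h)\to\infty$.

Now use (2.1) with $\sigma=\sigma_h$, and keep only the part of the nonnegative measure $\beta_{\sigma_h}$ outside $\overline\Omega$. There $\bar u=u_0$, so

$$G_h(x_h)\ge F^*(\sigma_h)\int_{\mathbb R^n\setminus\overline\Omega}\rho_h(x_h-z)\,dz-C\,(\rho_h*|\mathbb Au_0|)(x_h).$$

By (a), the integral tends to $\int_{\{z\cdot\nu>0\}}\rho(y-z)\,dz>0$. By (c), the last term is bounded. This proves the claim, and so $b=0$ a.e. ∎

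*Proof of Corollary C.* Since $t\lambda(t)\le2L$ for $t\ge1$, divergence of $\int_1^\infty t\lambda(t)\,dt$ implies (I).

For $|\xi|=1$ let $g(s)=F(s\xi)$. Then $g'\le F^\infty(\xi)$ and $g''\ge\lambda$. So for $s\ge1$,

$$F^\infty(s\xi)-F(s\xi)\ge sg'(s)-g(s)\ge g'(1)-g(1)+\int_1^st\lambda(t)\,dt.$$

This gives (B).

By Theorems A and B and (F4), any generalized minimizer $u$ lies in $u_0+W_0^{\mathbb A}$. By (F1), $\mathcal F(u)=m$. Uniqueness follows from strict convexity. ∎

## 6. Proof of Theorem D

By (1.1),

$$tf''(t)\le c_f\big(f'(2t)-f'(t)\big)\to0\qquad\text{as }t\to\infty.\tag{6.1}$$

The eigenvalues of $D^2F(z)$ are $f''(|z|)$ and $f'(|z|)/|z|$. So (H) holds, and $\lambda(t)\ge cf''(t)$ for $t\ge1$. The positive statements now follow from Corollary C and Theorem A.

Suppose $\int_1^\infty tf''<\infty$. By [BBM, §2], the scalar problem on $B_2\setminus\overline B_1$, with data $0$ on the inner sphere and a large constant on the outer sphere, has no $W^{1,1}$ solution. For $N>1$, add zero components to the data. The first component of a solution would solve the scalar problem, so again there is none. This proves part 1.

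For the rest of this section, assume $N=1$ and $\int_1^\infty\sqrt{tf''(t)}\,dt<\infty$.

### Step 1: a bounded profile with infinite slope

Let $a_i=2^if''(2^i)$. By (1.1), $1-f'(t)\le C\sum_{i\ge j}a_i$ for $t\ge2^j$. Hence

$$\int_1^\infty\sqrt{1-f'}\,dt\le C\sum_{j\ge0}2^j\sum_{i\ge j}\sqrt{a_i}\le C\sum_{i\ge0}2^i\sqrt{a_i}\le C\int_1^\infty\sqrt{tf''}\,dt<\infty.$$

Put $\varepsilon=1/(8c_f)$, and define $p(s)$ for $0<s<1$ by

$$1-f'(p(s))=\varepsilon s^2.$$

Then $p$ is $C^1$ and decreasing, $p(0+)=\infty$, and $f''(p)p'=-2\varepsilon s$. The set $\{p>t\}$ has length at most $\sqrt{(1-f'(t))/\varepsilon}$, so $p$ is integrable. Let $W(s)=\int_0^sp$.

### Step 2: a strict subsolution

Write points of $\mathbb R^n$ as $(x,y)\in\mathbb R\times\mathbb R^{n-1}$. For small $x>0$ and $|y|\le1$, set

$$k=2-|y|^2,\qquad s=x/k,\qquad w_0=W(s),\qquad q=\sqrt{1+4s^2|y|^2}.$$

Then $\nabla s=Je$, where $J=q/k$ and $e=(1,2sy)/q$ is a unit vector. For small $s$ we have $\frac12\le J\le2$. Direct computation gives

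$$\operatorname{div}e=\frac{2(n-1)s}q-\frac{8s^3|y|^2}{q^3},\qquad e\cdot\nabla J=O(s).$$

Let $t=|\nabla w_0|=p(s)J$ and $\sigma=DF(\nabla w_0)=f'(t)e$. Then

$$\operatorname{div}\sigma=f'(t)\operatorname{div}e+f''(t)\,p'(s)J^2+f''(t)\,p(s)\,e\cdot\nabla J.$$

As $s\to0$, uniformly in $y$, the three terms behave as follows.

- The first equals $2(n-1)s+o(s)$.
- The second is at least $-8c_f\varepsilon s=-s$, by (1.1).
- The third is $o(s)$, by (6.1).

So there is $a\in(0,\frac12)$ such that

$$\operatorname{div}\sigma>0\quad\text{for }0<x\le a,\ |y|\le1.\tag{6.2}$$

Moreover, $\sigma\to(1,0)$ uniformly as $x\to0$.

### Step 3: the boundary data

Let $\Omega=(0,a)\times\{|y|<1\}$. Construct a Cantor set $Z\subset(0,a)$ by repeatedly removing middle intervals. Arrange that the $2^j$ closed intervals of generation $j$ have length $\ell_j$, with $2^j\ell_j\to0$ and $W(\ell_j)\le4^{-j}$. Then $Z$ is Lebesgue null.

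Let $c$ be the Cantor function of $Z$, rising from $0$ to $1$, and let $z_0=\min Z$. Define

$$\varphi(x)=\int_0^xp\big(\operatorname{dist}(r,Z)\big)\,dr+c(x)+\mathbf 1_{\{x>z_0\}}.$$

The integral is at most $2W(a)+\sum_j2^{j+1}W(\ell_j)$, so $\varphi$ is bounded. Since $p$ is decreasing, for every $z\in Z$ we have

$$\varphi(x)\ge\varphi(z+)+W(x-z)\ \text{ for }x>z,\qquad\varphi(x)\le\varphi(z-)-W(z-x)\ \text{ for }x<z.\tag{6.3}$$

By Gagliardo's trace theorem, there is $u_0\in W^{1,1}(\Omega)$ with trace $\varphi(x)$ on $\partial\Omega$.

### Step 4: comparison

Let $u$ be any generalized minimizer, and let $z\in Z$. We claim that

$$u\ge\varphi(z+)\ \text{ a.e. on }\{x>z\},\qquad u\le\varphi(z-)\ \text{ a.e. on }\{x<z\}.\tag{6.4}$$

On $\Omega_z=\Omega\cap\{x>z\}$ put $w(x,y)=\varphi(z+)+w_0(x-z,y)$, and translate $\sigma$ accordingly. Then $w\in W^{1,1}(\Omega_z)$. By (6.3) and $k\ge1$, we have $w\le\varphi$ on $\partial\Omega\cap\{x>z\}$.

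Take $v\in u_0+W_0^{1,1}(\Omega)$. Let $\psi=(w-v)_+$ on $\Omega_z$ and $\psi=0$ elsewhere. Then $\psi\in BV(\Omega)$ has zero trace on $\partial\Omega$, and its only singular part is a jump on $\{x=z\}$. Below, $\psi$ on $\{x=z\}$ means the trace from $\Omega_z$. By (F1) and convexity,

$$m\le\overline{\mathcal F}(v+\psi)\le\mathcal F(v)+\int_{\Omega_z}\sigma\cdot\nabla\psi+\int_{\{x=z\}}\psi\,dy.$$

Integrate by parts on $\{x>z+\delta\}$ and let $\delta\to0$. Using (6.2), monotone convergence and $\sigma\to(1,0)$, we obtain

$$\int_{\Omega_z}\sigma\cdot\nabla\psi=-\int_{\Omega_z}\psi\operatorname{div}\sigma-\int_{\{x=z\}}\psi\,dy.$$

The two surface terms cancel, so

$$\int_{\Omega_z}(w-v)_+\operatorname{div}\sigma\le\mathcal F(v)-m.$$

Apply this to a minimizing sequence that converges to $u$ almost everywhere. Fatou's lemma and (6.2) give $u\ge w\ge\varphi(z+)$ on $\Omega_z$. The second inequality in (6.4) follows in the same way after the reflection $(x,u)\mapsto(a-x,-u)$.

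### Step 5: jump and Cantor parts

Let $Z_0$ be the countable set of endpoints of the construction intervals, and let $Z'=Z\setminus Z_0$. For a.e. $y$, the slice $u_y=u(\cdot,y)$ lies in $BV(0,a)$ and satisfies (6.4) for all $z\in Z_0$. In particular, $u_y$ jumps by at least $1$ at $z_0$.

If $z$ is a limit from the right of points of $Z_0$, then (6.4) gives $u_y(z+)=\varphi(z+)$. The analogous statement holds from the left. This has two consequences.

- $Du_y$ has no atoms in $Z'$.
- $Du_y(I)=D\varphi(I)$ for the interior $I$ of every construction interval.

Sum the second identity over generation $j$, and let $j\to\infty$. The unions of these interiors decrease to $Z'$. Therefore

$$Du_y(Z')=D\varphi(Z')=1.$$

Since $Z'$ is Lebesgue null, $u_y$ has a nonzero Cantor part. By the slicing theorem [AFP, Theorem 3.108], both the jump part and the Cantor part of $Du$ are nonzero. ∎

## 7. Proof of Theorem E

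A $\mu$-elliptic integrand is $\mu'$-elliptic for every $\mu'>\mu$, so we may assume $\mu\ge2$. Fix an open set $U\Subset\Omega$. For $x\in U$ and large $k$, put

$$h_k=2^{-k},\qquad z_k=P_{h_k}(x),\qquad t_k=1+|z_k|,\qquad o_k=\big(\rho_{h_k}*|\mathbb Au-z_k\mathcal L^n|\big)(x).$$

*Step 1: a regularity criterion.* Suppose that, for some $\alpha>0$,

$$G_{h_k}(x)\le C_xh_k^\alpha\ \text{ for all large }k,\qquad\liminf_{k\to\infty}h_k^\alpha t_k^{\mu-2}=0.\tag{7.1}$$

We show that $x\notin\Sigma$.

Let $q_k=o_k/t_k$. Apply (2.2) with $t=t_k$ and $\ell=ct_k^{-\mu}$. Together with $\rho_{h/2}\le C\rho_h$, this gives

$$\frac{q_k^2}{1+q_k}\le CG_{h_k}(x)\,t_k^{\mu-2},\qquad|z_{k+1}-z_k|\le Cq_kt_k.$$

Choose a large $j$ for which $\eta=h_j^\alpha t_j^{\mu-2}$ is small. As long as $k\ge j$ and $t_k\le2t_j$, the first inequality gives

$$q_k\le C_x\,\eta^{1/2}\,2^{-(k-j)\alpha/2}.$$

If $\eta$ is small enough, the resulting bounds on $|z_{k+1}-z_k|$ sum to at most $t_j$. By induction, $t_k\le2t_j$ for all $k\ge j$. Hence $z_k$ converges and $o_k\to0$. Since $\rho\ge c>0$ on $B_{1/2}$, it follows that $x\notin\Sigma$.

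*Step 2: the dimension bound.* If $|x-x'|\le h$, then $\rho_h(x-\cdot)\le C\rho_{4h}(x'-\cdot)$. So (2.1) gives

$$G_h(x)\le Ch^{-n}\int_{B_h(x)}G_{4h}(x')\,dx'.$$

Let $0<\gamma<2$ and $0<\delta<2-\gamma$. By Proposition 2, for large $k_0$ the measure

$$|\mathbb Au|+\sum_{k\ge k_0}h_k^{\delta-2}G_{4h_k}\mathcal L^n$$

is finite on $U$. Its upper $(n-\gamma)$-density is therefore finite at $\mathcal H^{n-\gamma}$-a.e. $x\in U$ [AFP, Theorem 2.56]. At such a point,

$$G_{h_k}(x)\le C_xh_k^{2-\gamma-\delta},\qquad t_k\le C_xh_k^{-\gamma}.\tag{7.2}$$

If $\gamma<2/(\mu-1)$, choose $\delta$ so small that $\alpha=2-\gamma-\delta>\gamma(\mu-2)$. Then (7.1) holds. Hence $\mathcal H^{n-\gamma}(\Sigma)=0$, which proves the dimension bound.

*Step 3: the case of* (I). Take $\gamma=1$ and $\delta=\frac12$ in (7.2). By Step 1, $\mathcal H^{n-1}$-a.e. $x\in\Sigma\cap U$ satisfies $\liminf_kh_k^{1/2}t_k^{\mu-2}>0$. Such a point satisfies

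$$|P_{h_k}(x)|\ge s_k:=h_k^{-1/(2\mu)}\quad\text{for all large }k.$$

Let $K\subset U$ be compact. By (4.2), each set $\bigcap_{k\ge j}S_{h_k,s_k}$ has content at most $C/\Psi(s_k)$ for all large $k$. It is therefore $\mathcal H^{n-1}$-null. Taking the union over $j$ and exhausting $\Omega$ gives $\mathcal H^{n-1}(\Sigma)=0$. ∎
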